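# Exponential fixation and the percolation phase diagram of majority dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that majority dynamics on $\mathbb Z^2$, started from independent spins of any density, fixates exponentially fast. The proof applies to every graph with degrees 3 or 4 in which each vertex lies on a short cycle. In particular, it covers the zero-temperature Ising dynamics on the hexagonal lattice. On $\mathbb Z^2$ we then show that the percolation threshold $p_c(t)$ is strictly decreasing, that it converges to the threshold $p_c(\infty)$ of the final state, and that the final state has a sharp and continuous phase transition. This proves the three conjectures of Amir and Baldasso for this model. We also prove $p_c(\infty)>1/2$, which disproves a conjecture of Alves and Baldasso.

## 1. Introduction

Let $G$ be a countable simple graph with all degrees equal to 3 or 4. Each vertex has a spin $\pm$ and a rate-one Poisson clock. When its clock rings, a vertex adopts the majority spin of its neighbours, keeping its own spin in a tie. Equivalently, **it flips if and only if at most one neighbour agrees with it**. Under $\mathbb P_p$ the initial spins are independent and equal to $+$ with probability $p$. We write $\sigma_t$ for the configuration at time $t$, taken right-continuous in $t$.

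On $\mathbb Z^2$ this is majority dynamics. On a cubic graph there are no ties, and it is the zero-temperature Glauber dynamics of the Ising model.

### Previous results

On $\mathbb Z^2$ and on the hexagonal lattice every spin flips finitely often [DS, NNS, TT], so there is a final state $\sigma_\infty$. Howard and Newman [HN] found numerical evidence of exponential convergence on the hexagonal lattice. Amir and Baldasso [AmB] conjectured it on $\mathbb Z^2$ for all $p$.

The best bounds I know of are stretched exponential. They rely on one of the two signs percolating, and so exclude $p=1/2$. They are due to Camia, Newman and Sidoravicius [CNS]; an extension of the range of $p$ is noted in [AlB].

On $\mathbb Z^2$, say that a configuration *percolates* if it has an infinite plus path. For $t\in[0,\infty]$ put
$$p_c(t)=\inf\{p:\mathbb P_p(\sigma_t\text{ percolates})>0\}.$$
For finite times, Amir and Baldasso proved that $p_c$ is continuous and non-increasing, that $1/2\le p_c(t)<p_c(0)$ for $t>0$, and that there is no percolation at $p_c(t)$. They conjectured that $p_c$ is strictly decreasing and that $p_c(t)\to p_c(\infty)$. They also asked whether $p_c(\infty)=1/2$, and whether $\sigma_\infty$ percolates at its threshold.

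Alves and Baldasso [AlB] proved sharpness at finite times, with one-arm bounds $\exp(-cn/(\log n)^\varepsilon)$. They conjectured true exponential decay, and also that $p_c(t)\to1/2$.

### New results

**Theorem 1.** *For every $\ell$ there are $C,c>0$ with the following property. Suppose that $G$ has all degrees in $\{3,4\}$ and that every vertex lies on a cycle of length at most $\ell$. Then for every $p\in[0,1]$, every vertex $x$ and every $t\ge0$,*
$$\mathbb P_p(x\text{ flips after time }t)\le Ce^{-ct}.$$
*The same holds if the spins outside a set $W$ are frozen at deterministic values, provided every vertex of $W$ lies on a cycle in $W$ of length at most $\ell$.*

This covers the square, hexagonal, kagome and diamond lattices. The exponential order is correct. On $\mathbb Z^2$, a minus spin surrounded by eight plus spins flips at its first ring, which gives the lower bound $(1-p)p^8e^{-t}$.

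A *$*$-path* in $\mathbb Z^2$ is a path that may also take diagonal steps.

**Theorem 2.** *For majority dynamics on $\mathbb Z^2$:*

*(a) $p_c(t)$ is strictly decreasing on $[0,\infty]$.*

*(b) $\lim_{t\to\infty}p_c(t)=p_c(\infty)>1/2$.*

*(c) At $p=p_c(\infty)$ the final state almost surely does not percolate. Crossing probabilities of large rectangles of any fixed shape stay bounded away from 0 and 1.*

*(d) Let $t\in[0,\infty]$. If $p<p_c(t)$, the probability that $\sigma_t$ has a plus path from the origin to distance $n$ decays exponentially in $n$. If $p>p_c(t)$, the same holds for minus $*$-paths.*

We do not address the dynamics on $\mathbb Z^d$ in which ties are broken by coin tosses.

### Ideas

For Theorem 1, we show that the space-time history of a disappearing minus spin is a tree, which depends on the rest of the process through a single time interval at a single vertex. Given that interval, the tree can be computed without knowing where some all-minus cycles were planted in the initial configuration. But the tree must avoid all of these cycles, so it cannot be large.

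The strict inequalities follow the scheme of Aizenman and Grimmett [AG]. The obstacle, pointed out in [AmB], is that a pivotal vertex might typically have an abnormally large range of influence. Section 4 rules this out. It uses covariances in place of pivotal probabilities, in the spirit of [DM], and a decomposition over scales similar to that in [DGRS]. Using a sharp-threshold theorem on a torus follows [BR].

### Conventions

The *data* of a vertex are its initial spin and its clock. A *causal chain* is a sequence of rings at decreasing times in which consecutive rings occur at equal or adjacent vertices. Erasing loops and taking a union bound over paths gives
$$\mathbb P(\text{a causal chain in }[0,T]\text{ goes from }x\text{ to distance }k)\le \frac{(4T)^k}{k!}\le\Big(\frac{4eT}{k}\Big)^k. \tag{1}$$
Almost surely, no two rings are simultaneous and every causal chain is finite.

We use two elementary facts throughout.

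- *Monotonicity.* Two processes with the same clocks and ordered initial states remain ordered. This is still true if some spins are prescribed at some times, provided the order holds there.
- *Persistence.* A vertex with two agreeing neighbours cannot flip. In particular, a monochromatic cycle never changes.

## 2. Exponential fixation

We prove the version of Theorem 1 with a set $W$; vertices outside $W$ have no clocks. By spin-flip symmetry it suffices to consider flips from $-$ to $+$. In this section constants depend only on $\ell$.

### The forest of lives

A *life* is a pair $(x,[b,d))$, where $[b,d)$ is a maximal time interval on which $x$ is minus. It is *born* at $b$ and *dies* at $d$. It is *mortal* if $d<\infty$. Two lives are *adjacent* if their vertices are neighbours and their intervals intersect.

Let $v$ be a mortal life. Any adjacent life that dies later than $v$ is alive when $v$ dies. By the flip rule there is at most one such life, which we call the *parent* of $v$. So every life adjacent to a mortal life is its parent or one of its children.

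Let $F(v)$ consist of $v$ and all its descendants. This set is finite, because each mortal life has finitely many children and the deaths along a line of descent form a causal chain. The only life outside $F(v)$ that can be adjacent to a member of $F(v)$ is the parent of $v$.

Let $\Gamma(v)\subset W$ be the set of vertices carrying lives of $F(v)$. It is connected.

**Lemma 3.** $|\Gamma(v)|\ge |F(v)|/2$.

*Proof.* Every adjacent pair meeting $F(v)$ consists of a member of $F(v)$ and its parent. So there are at most $|F(v)|$ such pairs. A life born at a positive time is adjacent to at least two lives born earlier, because all degrees are at least 3. Hence at most half the lives in $F(v)$ are born at positive times. The others are born at time 0 and therefore sit at distinct vertices. ∎

**Lemma 4.** *The probability that some mortal life $v$ at $x$ dies at a time $\ge t$ and has $|F(v)|\le t/8$ is at most $e^{-t/5}$.*

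*Proof.* Let $v$ die at time $d_0$ at the vertex $x_0=x$. Suppose $x_0$ rang before $d_0$, and let $s$ be its last such ring. At time $s$ the vertex $x_0$ is minus and has at least two minus neighbours. At time $d_0$ it has at most one. So a child of $v$, at a neighbour $x_1$, dies at some time $d_1\in(s,d_0)$.

Repeat this until reaching a life that dies at the first ring of its vertex. We obtain a walk $x_0,\dots,x_k$ with $k+1\le|F(v)|$. The time $d_k$ is the first ring of $x_k$, and each $d_i$ with $i<k$ is the first ring of $x_i$ after $d_{i+1}$.

For a fixed walk, the time $d_0$ defined by this recursion is a sum of $k+1$ independent mean-one exponentials. It exceeds $t$ with probability at most $2^{k+1}e^{-t/2}$. Summing over walks gives at most $8^{t/8}e^{-t/2}\le e^{-t/5}$. ∎

### The main estimate

**Lemma 5.** *The probability that some life $v$ at $x$ dies during $[t,t+1]$ and has $|\Gamma(v)|\ge n$ is at most $C(1+t)e^{-cn}$.*

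*Proof.* For each $z\in W$ choose a cycle $Q_z\subset W$ through $z$ of length at most $\ell$. By greedy colouring, partition $W$ into $m=m(\ell)$ classes $W_1,\dots,W_m$ such that the cycles indexed by any one class are pairwise disjoint. If $Q_z$ is initially monochromatic, then $z$ never flips, so $z\notin\Gamma(v)$.

Put $q=1-p$ and $q_0=32^{-m}/\ell$. Suppose first that $q\le q_0$. There are at most $16^n$ connected subsets of $W$ of size $n$ containing $x$, and each has at least $n/m$ vertices in one class. If such a set lies in $\Gamma(v)$, none of the corresponding cycles is initially all plus. So the probability in the lemma is at most $16^n(\ell q)^{n/m}\le2^{-n}$.

Now let $q\ge q_0$. It suffices to fix $j$ and bound the probability of a life $v$ as in the statement with $|\Gamma(v)\cap W_j|\ge n/m$.

*Planting.* Let $\varepsilon=q_0^\ell$. For $z\in W_j$, the law of the initial spins on $Q_z$ can be written as $\varepsilon\delta_-+(1-\varepsilon)\nu_z$, where $\delta_-$ is the point mass at all minus and $\nu_z$ is a probability measure.

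Sample $\tau_0$ with law $\nu_z$ on each of these cycles and with the original law elsewhere, all independently. Then *plant* each $Q_z$, $z\in W_j$, independently with probability $\varepsilon$. Let $\sigma_0$ be $\tau_0$ with the planted cycles set to minus. This has the correct law.

*Guesses.* A *guess* $g$ consists of a ring time $d\in[t,t+1]$ of $x$ and, optionally, a pair $(y,a)$. Here $y$ is a neighbour of $x$, and $a<d$ is either 0 or a ring time of $y$. The expected number of guesses is at most $4t+9$. Put $L_g=\{y\}\times[a,d)$, or $L_g=\varnothing$ if there is no pair.

Let $\tau^g$ be the dynamics on $[0,d)$ started from $\tau_0$, with the same clocks, and with the spin held at minus on $L_g$. Take the space-time set where $\tau^g$ is minus and remove $L_g$. In what remains, consider the component of $x$ just before time $d$, where paths may move along time lines in either direction, or along edges at a fixed time. Let $\Gamma_g$ be the set of vertices this component visits (empty if there is no such component).

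The guesses and the sets $\Gamma_g$ are functions of $\tau_0$ and the clocks. **They are therefore independent of the planting.**

*Claim.* Suppose a life $v$ of $\sigma$ at $x$ dies at $d\in[t,t+1]$. Let $g$ consist of $d$ and the vertex and birth time of the parent of $v$, if there is one. Then $\Gamma_g=\Gamma(v)$.

Since $\sigma$ is minus on $L_g$, monotonicity gives $\tau^g\ge\sigma$ on $[0,d)$. We show that $\tau^g$ is minus throughout every life of $F(v)$. Otherwise, let $s$ be the first time at which this fails, say for a life $u$ at the vertex $z$.

If $s=0$, then $z$ lies on a planted cycle. This is impossible, because $u$ is mortal.

If $s>0$, then $z$ rings at time $s$. Compare the spins of $z$ and its neighbours just before $s$. Those that are plus in $\sigma$ are plus in $\tau^g$. Those that are minus in $\sigma$ belong to $u$ or to a life adjacent to $u$, hence to $F(v)$ or to the parent of $v$. They are minus in $\tau^g$, by the choice of $s$ and the definition of $L_g$. So the two updates agree, which is a contradiction.

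The union of the lives in $F(v)$ is a component of the minus set of $\sigma$ on $[0,d)$ with $L_g$ removed. The minus set of $\tau^g$ contains this union and is contained in the minus set of $\sigma$. The claim follows.

Finally, condition on $\tau_0$ and the clocks. For a guess with $|\Gamma_g\cap W_j|\ge n/m$, the probability that no $Q_z$ with $z\in\Gamma_g\cap W_j$ is planted is at most $(1-\varepsilon)^{n/m}$. By the claim, the probability in the lemma is at most $m(4t+9)(1-\varepsilon)^{n/m}$. ∎

**Proof of Theorem 1.** By Lemmas 3–5, the probability that $x$ flips to plus during $[t,t+1]$ is at most $e^{-t/5}+C(1+t)e^{-ct/16}$. Sum over consecutive unit intervals. ∎

## 3. Locality and finite-size criteria

From now on the graph is $\mathbb Z^2$ or a large torus $\mathbb T_n=(\mathbb Z/n\mathbb Z)^2$. Put $B_r=[-r,r]^2\cap\mathbb Z^2$ and $S_r=B_r\setminus B_{r-1}$.

Let $\sigma^{W,\pm}$ be the dynamics that uses the data in $W$ and has all other spins frozen at $\pm$. Then $\sigma^{W,-}\le\sigma\le\sigma^{W,+}$.

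**Lemma 6.** *Suppose $W$ is a union of $2\times2$ blocks and $x$ is at distance at least $r$ from its complement. Then, uniformly in $p$,*
$$\mathbb P_p\big(\sigma^{W,+}_t(x)\ne\sigma^{W,-}_t(x)\text{ for some }t\le\infty\big)\le Ce^{-cr}.$$

*Proof.* A disagreement by time $r/100$ requires a causal chain from $x$ to distance $r-1$, which is controlled by (1). A first disagreement after that time requires a flip of $x$ in one of the two processes, which is controlled by Theorem 1. ∎

**Positive association.** Harris's theorem [H] says that a monotone continuous-time Markov chain on a finite partially ordered set preserves positive association if each jump is between comparable states.

On the torus it applies to the pairs $(\sigma^{W,-},\sigma)$ and $(\sigma,\sigma^{W,+})$. Indeed, a jump changes one vertex, and the three possible ordered pairs of spins at a vertex are totally ordered. So each of these pairs is positively associated at every $t\le\infty$. Applying the theorem to $\sigma^{B_k,+}$ and using Lemma 6 shows that $\sigma_t$ on $\mathbb Z^2$ is also positively associated for every $t\le\infty$.

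**Circuits.** On $\mathbb Z^2$, let $a_r^+(p,t)$ be the probability that $\sigma_t$ has a plus circuit in $B_{2r}\setminus B_r$ surrounding $B_r$. It is non-decreasing in $p$ and, by persistence, in $t$. Define $a_r^-(p,t)$ in the same way using minus $*$-circuits.

We use the Russo–Seymour–Welsh theorem of Köhler-Schindler and Tassion [KT, Theorem 1]. For each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ such that every positively associated bond percolation with the symmetries of $\mathbb Z^2$ satisfies
$$\mathbb P(\text{long crossing})\ge\psi_\rho\big(\mathbb P(\text{short crossing})\big)$$
for the $2\rho k\times2k$ rectangle, for every $k$.

Apply this to the edges with two plus endpoints. It shows that plus crossing probabilities of rectangles with sides comparable to $r$ tend to 0 together, and tend to 1 together. A circuit contains a rectangle crossing, and can be built from four rectangle crossings. A minus $*$-crossing exists exactly when there is no plus crossing in the other direction. Hence, along any sequence of parameters $(r,p,t)$ with $r\to\infty$,
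$$a_r^+\to0\iff a_r^-\to1,\qquad a_r^+\to1\iff a_r^-\to0. \tag{2}$$

We also need local versions of these events. Let $W=B_{3r}\setminus B_{\lfloor r/2\rfloor}$. Let $E_r^+$ be the event that $\sigma_t^{W,-}$ has the plus circuit above. Let $E_r^-$ be the event that $\sigma_t^{W,+}$ has the minus $*$-circuit.

These events depend only on the data in $W$, and they imply the corresponding events for $\sigma_t$. By Lemma 6,
$$\mathbb P_p(E_r^\pm)\ge a_r^\pm(p,t)-Ce^{-cr}. \tag{3}$$
Their probabilities are polynomials in $p$, and are continuous in $t$ at $t=\infty$.

**Lemma 7.** *Fix $p\in[0,1]$ and $t\in[0,\infty]$.*

*(i) If $\liminf_r a_r^+(p,t)=0$, then for all $p'$ near $p$, plus paths in $\sigma_t$ have exponential decay.*

*(ii) If $\limsup_r a_r^+(p,t)=1$, then for all $p'$ near $p$, minus $*$-paths in $\sigma_t$ have exponential decay and $\sigma_t$ percolates. If $t=\infty$, then $\sigma_s$ also percolates under $\mathbb P_p$ for all large finite $s$.*

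*(iii) If $\limsup_r a_r^+(p,t)<1$, then $\sigma_t$ almost surely does not percolate.*

*Proof.* (i) Let $\varepsilon_0$ be a small absolute constant. By (2) and (3), $\mathbb P_p(E_r^-)>1-\varepsilon_0$ for some $r$. This remains true for $p'$ near $p$.

Call $z\in\mathbb Z^2$ *bad* if the translate of $E_r^-$ by $rz$ fails. These events are independent at mutual sup-distance greater than 6. A plus path of diameter greater than $4r$ can meet $rz+B_r$ only if $z$ is bad. So a long plus path yields a proportionally long $*$-path of bad sites. A self-avoiding $*$-path of $k$ bad sites from the origin exists with probability at most $8^k\varepsilon_0^{k/169}$. This gives exponential decay.

(ii) Use the same argument with $E_r^+$. By Borel–Cantelli, only finitely many minus $*$-circuits surround the origin, so there is an infinite plus path. The last assertion follows from continuity of $\mathbb P_p(E_r^+)$ at $t=\infty$.

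(iii) The events $E^-_{7^k}$ are independent. By (2) and (3), their probabilities are bounded below for large $k$. So infinitely many of them occur. ∎

Call $(p,t)$ **$\delta$-critical** if $p\in[\delta,1-\delta]$ and $a_r^+(p,t)\in[\delta,1-\delta]$ for all $r\ge1/\delta$.

Lemma 7 at $p=0$ and $p=1$ gives $0<p_c(t)<1$. Neither (i) nor (ii) can apply at $p_c(t)$. Therefore
$$(p_c(t),t)\text{ is }\delta\text{-critical for some }\delta=\delta(t)>0. \tag{4}$$
Together with (iii) and [KT], this proves **Theorem 2(c)**.

By (ii) and (iii), $\sigma_t$ percolates exactly when $\limsup_r a_r^+(p,t)=1$. So $p_c$ is non-increasing on $[0,\infty]$. Part (ii) now gives **the limit in Theorem 2(b)** and **the supercritical half of Theorem 2(d)**.

## 4. Pivotal vertices see a typical environment

Each remaining assertion says that criticality cannot persist along some interval of parameters. We prove these assertions on $\mathbb T_n$.

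Add a vertex at the centre of each face and join it to the four corners. This gives a triangulation. Give each centre an independent sign, its *mark*, which is plus with probability $\lambda$. Marks do not affect the dynamics. We count each mark as part of the data of the lower-left corner of its face. Let
$$A=\{\text{at time }t\text{ the triangulation has a non-contractible plus cycle}\}.$$
The mark of a face whose four corners agree is irrelevant to $A$.

We consider two settings.

- **Setting I:** $\lambda=0$ and $(p,t)$ is $\delta$-critical.
- **Setting II:** $\lambda\in[1/4,3/4]$, $(p,t)=(1/2,\infty)$, and this point is $\delta$-critical. Here we redefine $E_r^-$ using ordinary minus circuits. By symmetry it then has the same probability as $E_r^+$.

In both settings, $E_r^\pm$ produces a circuit of sign $\pm$ around $B_r$ in the triangulation. By (2) and (3),
$$\mathbb P(E_r^\pm)\ge c\qquad\text{for }r_0\le r\le n/10.$$
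In this section $c,C,r_0$ depend only on $\delta$, and $n$ is large.

Let $\sigma^\oplus$ and $\sigma^\ominus$ be the processes obtained by setting the initial spins in $B_1$ to plus and to minus. In both, $B_1$ never changes. Define
$$\mathcal P=\{A\text{ holds for }\sigma^\oplus\text{ but not for }\sigma^\ominus\},\qquad J=\mathbb P(\mathcal P).$$
By monotonicity, $\mathcal P$ occurs whenever changing the data at the origin can change $\mathbf 1_A$.

**Lemma 8.** $n^2J\ge c\log n$.

*Proof.* Let $r=\lfloor n/20\rfloor$. Place 15 translates of $B_r$ as evenly as possible along a horizontal circle of the torus, and consider circuits around them in the corresponding translates of $B_{2r}$. Consecutive circuits intersect, because their interiors overlap and neither can contain the other. By positive association, $\mathbb P(A)\ge c$.

Two such chains of minus circuits, one horizontal and one vertical, prevent $A$. So $\mathbb P(A^c)\ge c$ as well.

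The theorem of [BKKKL] concerns a Boolean function $f$ of $N$ independent variables with values in standard probability spaces. It provides a variable such that, with probability at least $c\operatorname{Var}(f)\log N/N$, the other variables do not determine $f$. Apply it to $\mathbf 1_A$ with $N=n^2$, and use translation invariance. ∎

**Proof of the subcritical half of Theorem 2(d).** Let $0<p<p_c(t)$. If Lemma 7(i) does not apply, then (4) and monotonicity show that all points of $[p,p_c(t)]\times\{t\}$ are $\delta$-critical for a single $\delta$.

On $\mathcal P$, some assignment of the nine initial spins in $B_1$ makes one of them pivotal for $A$. Russo's formula therefore gives $\partial_p\mathbb P(A)\ge\delta^9n^2J/9\ge c\log n$ throughout the interval. This is impossible for large $n$. ∎

Let $A_r^\pm$ be the event that $A$ holds after overwriting $\sigma_t$ by $\pm$ on $B_r$. Put $\mathrm{Piv}_r=A_r^+\setminus A_r^-$.

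**Lemma 9.** *For $r_0\le r\le n/10$, we have $\mathbb P(\mathrm{Piv}_r)\le Cr^2J$.*

*Proof.* Suppose a monochromatic circuit surrounds $B_r$. Then $A$ does not depend on the spins in $B_r$. Indeed, a non-contractible plus cycle can be rerouted along the circuit if the circuit is plus, and cannot enter it if it is minus. By positive association of the pairs in Section 3,
$$\mathbb P(A\cap E_r^+)=\mathbb P(A_r^+\cap E_r^+)\ge\mathbb P(A_r^+)\,\mathbb P(E_r^+),$$
$$\mathbb P(A\cap E_r^-)=\mathbb P(A_r^-\cap E_r^-)\le\mathbb P(A_r^-)\,\mathbb P(E_r^-).$$
Consequently,
$$\mathbb P(\mathrm{Piv}_r)\le\frac{\operatorname{Cov}(\mathbf 1_A,\mathbf 1_{E_r^+})}{\mathbb P(E_r^+)}-\frac{\operatorname{Cov}(\mathbf 1_A,\mathbf 1_{E_r^-})}{\mathbb P(E_r^-)}.$$

Resample the data in $B_{3r}$ one vertex at a time. Each step changes $\mathbf 1_A$ with probability at most $J$, and the final value is independent of $E_r^\pm$. So both covariances have absolute value at most $|B_{3r}|J$. ∎

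For $W=B_{3r}\setminus B_r$, define the *shielding event*
$$G_r=\{\sigma^{W,+}\text{ and }\sigma^{W,-}\text{ agree on }S_{2r}\text{ at all times}\}.$$
It depends only on the data in $W$, and $\mathbb P(G_r^c)\le Ce^{-cr}$ by Lemma 6.

On $G_r$, the trajectories on $S_{2r}$ are the same whatever the spins outside $W$ do. So no intervention inside $B_r$ affects the trajectories on or outside $S_{2r}$. Likewise, the trajectories in $B_{2r}$ are determined by the data in $B_{3r}$.

In particular, $\mathcal P\cap G_r\subset\mathrm{Piv}_{2r}\cap G_r$, and the latter event depends only on the data outside $B_r$.

**Lemma 10.** *Let $H$ depend only on the data in $B_R$, where $r_0\le R\le n/30$. Then*
$$\mathbb P(\mathcal P\cap H)\le CR^2\,\mathbb P(H)\,J+Ce^{-cn}.$$

*Proof.* Consider the radii $r_k=3^kR\le n/30$. The probability that no $G_{r_k}$ occurs is at most $Ce^{-cn}$. Otherwise, let $k$ be the first index for which it occurs.

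The events $H$, $G_{r_{k-1}}^c$ (omitted if $k=0$) and $G_{r_k}\cap\mathrm{Piv}_{2r_k}$ depend on disjoint sets of data. By Lemma 9, the sum over $k$ contributes at most
$$\mathbb P(H)\Big(CR^2J+\sum_{k\ge1}Ce^{-cr_{k-1}}r_k^2J\Big)\le C'R^2\,\mathbb P(H)\,J.\qquad∎$$

For a large integer $K$, let $\mathcal G$ be the event that all of the following hold.

1. $G_K$ and $G_{9K}$ occur.
2. No causal chain in $[0,K]$ starting in $B_{9K}$ leaves $B_{26K}$.
3. There are at most $2K|B_{27K}|$ rings in $B_{27K}\times[0,K]$.
4. Neither $\sigma^\oplus$ nor $\sigma^\ominus$ has a flip in $B_{18K}$ after time $K$.

Because it includes $G_{9K}$, the event $\mathcal G$ depends only on the data in $B_{27K}$. By Lemma 6, (1), a Poisson tail bound and Theorem 1, $\mathbb P(\mathcal G^c)\le Ce^{-cK}$.

Apply Lemma 10 with $H=\mathcal G^c$, and then Lemma 8. For every sufficiently large fixed $K$ and all large $n$,
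$$\mathbb P(\mathcal P\cap\mathcal G)\ge \frac J2-Ce^{-cn}\ge \frac{c\log n}{n^2}. \tag{5}$$

## 5. The strict inequalities

### Local modifications

A *modification* changes some initial spins in $B_{27K}$ and deletes some rings in $B_{27K}\times[0,K]$. In Setting II it may also change marks belonging to $B_{27K}$.

**Lemma 11.** *Suppose that every outcome in $\mathcal P\cap\mathcal G$ has a modification belonging to an event $\mathcal E$. Then $\mathbb P(\mathcal E)\ge c(\delta,K)\,n^{-2}\log n$.*

*Proof.* Resample the initial spins and marks of $B_{27K}$. In $B_{27K}\times[0,K]$, keep each ring with probability $1/2$ and add independent rings at rate $1/2$. This preserves the law of the data. By condition 3, it performs any prescribed modification with probability at least $c(\delta,K)>0$. Now use (5). ∎

**Lemma 12.** *Suppose $\mathcal G$ occurs and $T\le K$. Let $\zeta$ be any configuration agreeing with $\sigma_T^\ominus$ outside $B_{8K}$. Then some modification makes the configuration at time $T$ exactly $\zeta$, without changing any ring after time $T$.*

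*Proof.* Start from the data of $\sigma^\ominus$. Let $\mathcal R$ consist of the rings in $B_{9K}\times[0,T]$ and all rings reachable from them by causal chains. By condition 2, these rings occur in $B_{26K}$. At each vertex they form an initial segment of its rings.

Delete $\mathcal R$. Give each affected vertex, as its new initial spin, the spin it had just after its last ring in $\mathcal R$.

Consider a remaining ring at $(x,s)$ with $s\le T$. No ring later than $s$ at $x$ or at a neighbour of $x$ lies in $\mathcal R$, since otherwise $(x,s)\in\mathcal R$. By induction in time, every remaining ring therefore sees the same spins as before. So the configuration at time $T$ is unchanged.

No vertex of $B_{9K}$ now rings during $[0,T]$. Hence no update up to time $T$ reads a spin of $B_{8K}$, and we may set the initial spins there equal to $\zeta$. ∎

### Proof of Theorem 2(a)

Since $p_c$ is non-increasing, it suffices to rule out $p_c(t_1)=p_c(t_2)=p$ with $t_1<t_2<\infty$. In that case, (4) and monotonicity of $a_r^+$ in time show that all $(p,t)$ with $t\in[t_1,t_2]$ are $\delta$-critical for a single $\delta$. Work in Setting I with $K\ge t_2$.

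In a configuration where $A$ fails, call a minus vertex *ripe* if it has at least three plus neighbours and flipping it makes $A$ hold. Plus cycles persist, so
$$\frac{d}{dt}\mathbb P(A)=n^2\,\mathbb P(\text{the origin is ripe in }\sigma_t). \tag{6}$$

We claim that on $\mathcal P\cap\mathcal G$, the configuration $\sigma_t^\ominus$ can be changed within $B_{3K}$ so that some vertex of $B_{3K}$ is ripe.

Since $G_K$ occurs, $A$ fails when $B_{2K}$ is all minus and holds when it is all plus. Changing these spins one at a time, we find a configuration in which $A$ holds and every non-contractible plus cycle passes through a certain vertex $w\in B_{2K}$.

Let $\gamma$ be a shortest such cycle. It has no chord, because a chord would split it into two shorter cycles, one of them non-contractible. Let $w_1,w_2$ be the neighbours of $w$ on $\gamma$. Set to minus all vertices off $\gamma$ within distance 2 of $w$. Now each of $w,w_1,w_2$ has exactly two plus neighbours.

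Choose a minus neighbour $u$ of $w$. Make $u$ plus and $w$ minus. If $A$ now fails, then $w$ is ripe.

Otherwise there is a non-contractible plus cycle $\gamma'$, and every such cycle passes through $u$. The cycle $\gamma'$ avoids $w_1$ and $w_2$, since each of them now has only one plus neighbour. Make $u,w_1,w_2$ minus and $w$ plus. Then $w$ has no plus neighbour, so $A$ fails. The vertex $u$ is adjacent to three plus vertices, namely $w$ and its two neighbours on $\gamma'$. Flipping $u$ restores $\gamma'$. So $u$ is ripe, which proves the claim.

By Lemma 12 with $T=t$, Lemma 11 and translation invariance, the right side of (6) is at least $c\log n$, uniformly in $t\in[t_1,t_2]$. Integrating gives a contradiction for large $n$. ∎

### Proof that $p_c(\infty)>1/2$

We first need a routing lemma. Let
$$D=\{x:|x|_1\le5K\},\qquad \partial D=\{x:|x|_1=5K\}.$$
Then $B_{2K}\subset D\setminus\partial D$ and $D\subset B_{8K}$. Tile the square $\Sigma=\{0,\dots,23\}^2$ by $2\times2$ blocks, and give the blocks alternating signs as on a checkerboard.

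**Lemma 13.** *Let $K\ge30$. Suppose that at most six distinct vertices of $\partial D$, called terminals, have been given signs. Then there are vertex-disjoint lattice paths in $D\setminus\Sigma$, one from each terminal, each ending next to a block of its terminal's sign.*

*Proof.* Let there be $k$ terminals. Define six targets $z_i=(4i+1,24)$, $0\le i\le5$. Delete from $D$ all vertices of $\{-1,\dots,24\}^2$ except the targets. The remaining graph contains three families of disjoint paths or circuits.

The first family consists of $k$ paths from the terminals to $\{|x|_1=50\}$. To construct it, we move the $k$ occupied vertices from the sphere $|x|_1=r$ to the sphere $|x|_1=r-1$ as follows. Choose an unoccupied vertex of the sphere in each open quadrant. These four vertices cut the sphere into four arcs, each containing one point on a coordinate axis. Translate each arc by the unit step that moves its axis point towards the origin. This map is injective.

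The second family consists of the six vertical paths going up from the targets to $\partial D$. The third consists of the circuits $S_{51},\dots,S_{56}$.

Each circuit meets every path of the first two families. A set of fewer than $k$ vertices misses a member of each family, so it cannot separate the terminals from the targets. Menger's theorem gives $k$ disjoint paths from the terminals to the targets.

Finally, $z_i$ and $z_i+(1,0)$ are adjacent to blocks of opposite signs. Extend each path by this extra step if necessary. ∎

Suppose now that $p_c(\infty)\le1/2$. By (4), $a_r^+(1/2,\infty)$ is bounded below for large $r$. By symmetry, $a_r^-(1/2,\infty)\ge a_r^+(1/2,\infty)$. So (2) shows that $(1/2,\infty)$ is $\delta$-critical for some $\delta$. Work in Setting II.

Let $\mathcal M$ be the set of faces with a corner in $B_{18K}$. Keeping all other marks fixed, call a spin configuration *undecided* if $A$ holds when all marks of $\mathcal M$ are plus and fails when they are all minus.

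*Claim.* Every outcome in $\mathcal P\cap\mathcal G$ has a modification whose final state is undecided.

The claim finishes the proof. In an undecided state, changing the marks of $\mathcal M$ one at a time produces a pivotal mark. Lemma 11, translation invariance and Russo's formula then give $\partial_\lambda\mathbb P(A)\ge c\log n$ for all $\lambda\in[1/4,3/4]$. This is impossible for large $n$.

*Proof of the claim.* If $\sigma^\oplus_\infty$ or $\sigma^\ominus_\infty$ is undecided, it suffices to change the initial spins in $B_1$. So assume that neither is.

*Step 1: choosing paths outside $D$.* By assumption, $\sigma_\infty^\oplus$ has a non-contractible plus cycle using no centre of $\mathcal M$. Also, $A$ fails for $\sigma_\infty^\ominus$ even when all marks of $\mathcal M$ are plus.

When $A$ fails, the classes of minus cycles generate the first homology of the torus. This is the usual duality for a triangulation: plus clusters lift to finite clusters in the plane, and closed paths can be rerouted along the minus circuits surrounding them. So the homology is generated by minus cycles of $\sigma_\infty^\ominus$ using no centre of $\mathcal M$.

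An *excursion* is a piece of one of these plus or minus cycles that leaves $D$, has its endpoints in $\partial D$, and has no other vertex in $D$. Its homology class is obtained by closing it inside $D$. The class of a cycle meeting $D$ is the sum of the classes of its excursions.

Since $G_K$ occurs, the two final states agree outside $B_{2K}$. In particular, the plus cycle meets $D$. We can therefore choose:

- one plus excursion with nonzero class;
- two minus objects with linearly independent classes, each an excursion or a cycle avoiding $D$.

All three objects are present in $\sigma_\infty^\ominus$. They have at most six endpoints, which we take as terminals.

If the plus terminals are joined by plus paths inside $D$, then $A$ holds. If the minus terminals are joined by minus paths inside $D$, then $A$ fails, because any non-contractible cycle must intersect one of two closed paths with independent classes.

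*Step 2: inserting the checkerboard.* By condition 4, $\sigma_K^\ominus=\sigma_\infty^\ominus$ on $B_{18K}$. Obtain $\zeta$ from $\sigma_K^\ominus$ by placing the checkerboard on $\Sigma$ and giving each path of Lemma 13 the sign of its terminal. Use Lemma 12 with $T=K$ to obtain a modified process $\sigma'$ with $\sigma'_K=\zeta$.

*Step 3: the construction survives.* Consider the trajectory equal to $\sigma^\ominus$ before time $K$ and to $\sigma'$ from time $K$ on. Outside $B_{9K}$ it obeys the dynamics with the original data. Since $G_{9K}$ occurs, it agrees with $\sigma^\ominus$ on and outside $S_{18K}$. In particular, no vertex of $S_{18K}$ flips in $\sigma'$ after time $K$.

Let $X$ consist of $\Sigma$, the new paths, and the lattice vertices of the three chosen objects. These objects use no centre of $\mathcal M$. So at time $K$, every vertex of $X\cap B_{18K-1}$ has at least two lattice neighbours in $X\cap B_{18K}$ of its own sign. No vertex of $X\cap B_{18K}$ can therefore be the first of this set to flip after time $K$.

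Hence $\sigma'_\infty$ contains the checkerboard, the new paths and the three chosen objects.

If all marks of $\mathcal M$ are plus, the plus blocks are joined to one another through face centres. The plus terminals are then joined, and $A$ holds. If all these marks are minus, the minus blocks and minus terminals are joined in the same way, and $A$ fails. So $\sigma'_\infty$ is undecided.

This proves the claim and completes the proof of Theorem 2. ∎
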